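\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Fq}{\mathbb{F}_q}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\HIG}{{\rm HIG}}
\newcommand{\MIC}{{\rm MIC}}
\newcommand{\GL}{{\rm GL}}

\title[The Exact Range of the Nonabelian Hodge Correspondence]{The Exact Range of the Nonabelian Hodge Correspondence for Principal Bundles in Positive Characteristic}
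\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a nonabelian Hodge correspondence on $W_2$-liftable varieties for every connected reductive group in every positive characteristic. It extends the correspondence of Sheng--Sun--Wang to bad primes and to a larger class of nilpotent objects, and its logarithmic version holds on root stacks of arbitrary orders with no condition on residues. We then show that the nilpotency condition is optimal: for each $p$ there is one projective surface, liftable to characteristic zero, on which no larger range of Higgs fields admits a Cartier transform that is \'etale local and compatible with families. As an intermediate step, we construct and characterize the exponential of an element with $x^{[p]}=0$ in all characteristics.
\end{abstract}

\maketitle

\section{Introduction}

On a smooth variety that lifts modulo $p^2$, Ogus--Vologodsky identified nilpotent Higgs bundles and nilpotent flat bundles of exponent $\leq p-1$ \cite{OV07}. Lan--Sheng--Zuo rebuilt this equivalence by exponential twisting \cite{LSZ15}, and Sheng--Sun--Wang carried the method over to a split reductive group $G$ \cite{SSW24}. Their theorem has two hypotheses. The prime $p$ must be good for $G$, and the Higgs field or $p$-curvature must lie locally in the Lie algebra of the unipotent radical of a parabolic subgroup, this radical having nilpotency class less than $p$. The second hypothesis is restrictive. For $\GL_2$ on a surface it omits some objects of the Ogus--Vologodsky correspondence, and for $E_8$ in characteristic two it would allow only the zero field.

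In this paper we determine the range in which the correspondence holds, for all $G$ and all $p$.

\medskip

We now describe the setting and the results. Let $k$ be a perfect field of characteristic $p$, let $X$ be a smooth variety over $k$ with Frobenius twist $X'$, and let $G$ be a connected reductive group over $k$ with Lie algebra $\g$. We say that a Higgs field $\theta:T_{X'}\to E(\g)$ has \emph{exponent $<p$} if it is the differential of a homomorphism $\phi$ from the vector group $T_{X'}$ to $\Aut(E)$ such that the polynomial map $\Ad\circ\phi$ has degree less than $2p$. Such a $\phi$ turns out to be unique. For a flat $G$-bundle we ask the same of the $p$-curvature, with $\phi$ horizontal. This defines two categories:
\begin{itemize}
\item $\HIG_{<p}(X'/k,G)$, the $G$-Higgs bundles of exponent $<p$ on $X'$;
\item $\MIC_{<p}(X/k,G)$, the flat $G$-bundles of exponent $<p$ on $X$.
\end{itemize}
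For $\GL_n$ the condition is exactly that of Ogus--Vologodsky. It is compared with the condition of \cite{SSW24} in \S\ref{subsect_nil}.

\begin{thm}[Theorems \ref{thm_main} and \ref{thm_stab}]\label{intro_main}
For any $p$ and $G$, a $W_2(k)$-lifting of $X$ determines an equivalence between $\HIG_{<p}(X'/k,G)$ and $\MIC_{<p}(X/k,G)$. If $X$ is projective, the equivalence preserves $R$-semistability and $R$-stability.
\end{thm}

Next let $D=\sum D_i$ be a normal crossing divisor with smooth components. For positive integers $\boldsymbol d=(d_i)$, let $\mathscr X_{\boldsymbol d}$ be the root stack of $(X,D)$. Bundles on root stacks are the form in which parahoric torsors enter \cite{SSW24}, where the $d_i$ are prime to $p$ and the residues are nilpotent. We need neither assumption.

\begin{thm}[Theorem \ref{thm_log}]\label{intro_log}
For any $\boldsymbol d$, a $W_2(k)$-lifting of $(X,D)$ determines an equivalence between logarithmic $G$-Higgs bundles of exponent $<p$ on $\mathscr X'_{p\boldsymbol d}$ and logarithmic flat $G$-bundles of exponent $<p$ on $\mathscr X_{\boldsymbol d}$. If $X$ is projective, it preserves both stability conditions.
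\end{thm}

Our third result is a converse to Theorem \ref{intro_main}. A \emph{range} is a condition on commuting tuples in $\g$ which is preserved by base change, conjugation and linear combinations, and which can be tested on a dense open subset of the base. An \emph{inverse Cartier transform} for a range turns the Higgs bundles in that range into flat bundles with the corresponding $p$-curvature. It is required to extend Cartier descent, to be \'etale local and to work in families (Definitions \ref{defn_range} and \ref{defn_transform}). It need not be an equivalence, nor be built from a lifting or from exponentials.

\begin{thm}[Theorem \ref{thm_opt}]\label{intro_opt}
Let $k$ be algebraically closed. There is a smooth projective surface $X_0$ over $k$, liftable to $W(k)$, such that for every $G$ and every range $\mathcal R$ the following are equivalent:
\begin{enumerate}
\item all members of $\mathcal R$ have exponent $<p$;
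\item $\mathcal R$ admits an inverse Cartier transform on every $W_2(k)$-liftable smooth variety;
\item $\mathcal R$ admits an inverse Cartier transform on $X_0$.
\end{enumerate}
\end{thm}

Both directions rest on the following statement. Its proof is uniform and does not use the classification of nilpotent orbits in characteristic $p$.

\begin{thm}[Theorems \ref{thm_height} and \ref{thm_exp}]\label{intro_exp}
Let $k$ be algebraically closed and let $x\in\g$ satisfy $x^{[p]}=0$. There is a rational cocharacter for which $x$ has weights $\geq1$ and $\g$ has weights $<p$. Moreover, there is a unique homomorphism $\phi:\Ga\to G$ with $d\phi(1)=x$ and $\deg(\Ad\circ\phi)<2p$.
\end{thm}

\medskip

We close the introduction by indicating what is taken from earlier work.

Exponentials on unipotent groups of class less than $p$ are due to Serre and Seitz \cite{Ser94,Sei00}, and gluing them by the Bruhat decomposition follows Serre's treatment of large $p$ \cite{Ser98}. In good characteristic, the variety $\{x^{[p]}=0\}$ was described in \cite{CLNP03}, and its exponential map was constructed by Sobaje \cite{Sob15,Sob18}; see also \cite{McN02,BDP17}. In bad characteristic this variety was computed case by case in \cite{UGA05}. Our comparison of optimal cocharacters in characteristics $p$ and $0$ is in the spirit of Clarke--Premet \cite{CP13}.

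Once the exponential is available, the gluing in \S\ref{sect_corr} is that of \cite{LSZ15,SSW24}, and it can be viewed as a $G$-bundle form of the divided power correspondence \cite[Theorem 2.8]{OV07}. Relative and nonlinear versions of exponential twisting appear in \cite{HQS24} and \cite{She25}. That logarithmic Cartier descent leads to a $p$-th root stack is a point of view which we take from Barz \cite{Bar25}.

The surface $X_0$ is a Godeaux--Serre variety in the form given by Raynaud \cite{Ray79}. Petrov used approximations of classifying stacks to show that the Deligne--Illusie decomposition can fail on liftable varieties of dimension $p+1$ \cite{Pet23}. Zhang found a different obstruction to prescribing the $p$-curvature, on varieties that do not lift \cite{Zha26}. Theorem \ref{intro_opt} does not exclude larger correspondences on special varieties, such as the twisted correspondence of Chen--Zhu on curves \cite{CZ15}.

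\section{Preliminaries}

\subsection{$G$-Higgs bundles and flat $G$-bundles}

Let $S$ be a smooth $k$-scheme and let $X\to S$ be smooth, with relative Frobenius $F:X\to X'$. Tangent sheaves, differentials and connections are relative to $S$. A \emph{$G$-Higgs bundle} on $X'$ is a $G$-bundle $E$ with a linear map $\theta:T_{X'}\to E(\g)$ whose values commute. A \emph{flat $G$-bundle} on $X$ is a $G$-bundle $V$ with an integrable connection $\nabla$. Its $p$-curvature is a horizontal linear map $\psi:F^*T_{X'}\to V(\g)$. We compute in the vector bundles attached to a faithful representation of $G$.

Cartier descent says that $E\mapsto(F^*E,\nabla^{can})$ is a tensor equivalence from quasi-coherent sheaves on $X'$ to integrable connections with zero $p$-curvature \cite[Theorem 5.1]{Kat70}. It therefore applies to torsors under smooth affine groups, and to morphisms between affine $X'$-schemes.

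Suppose that $S=\Spec k$ and that $X$ is projective and polarized. Give $X'$ the induced polarization. Let $\sigma$ be a reduction to a maximal parabolic subgroup $P$, defined outside codimension two and compatible with $\theta$ or $\nabla$. A character $\chi$ of $P$ then gives a line bundle $L(\sigma,\chi)$. The object is \emph{$R$-semistable} (resp.\ \emph{$R$-stable}) if $\deg L(\sigma,\chi)\geq0$ (resp.\ $>0$) for all such $\sigma$ and all nontrivial antidominant $\chi$ that are trivial on the center \cite[\S2.1]{SSW24}.

\subsection{Cocharacters}\label{subsect_cochar}

From here to the end of \S\ref{subsect_exp}, we work over an algebraically closed field $K$ of characteristic $p$. Let $T$ be a maximal torus, with cocharacter lattice $Y(T)$, root homomorphisms $u_\alpha$ and root vectors $e_\alpha$. The pair $(G,T)$ has a split model over $\mathbb Z$. To \emph{lift} an element means to lift it to this model over $W(K)$, and then to view it over an algebraic closure of the fraction field.

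A rational cocharacter $\lambda$ grades $\g$. We write $\g_{\lambda=a}$ and $\g_{\lambda\geq a}$ for the graded and filtered pieces, and $\|\lambda\|$ for the largest weight on $\g$. Let $P_\lambda$ be the associated parabolic subgroup and $G_\lambda$ the centralizer of $\lambda$. Conjugating $\lambda$ by $P_\lambda$ does not change the filtration. We use two standard facts.
\begin{enumerate}
\item[(F1)] Two such filtrations can be defined by cocharacters of one torus, because two parabolic subgroups share a maximal torus.
\item[(F2)] Let $\lambda\in Y(T)_{\mathbb Q}$, and let $\mathcal O$ be a valuation ring with algebraically closed fraction field. If $x\in\g(\mathcal O)$ is conjugate into $\g_{\lambda\geq1}$ over the fraction field, then it is so under $G(\mathcal O)$, because $G/P_\lambda$ is proper.
\end{enumerate}

Now let $G$ be semisimple, and fix a Weyl-invariant rational inner product on $Y(T)$ with norm $|\cdot|$. For a nilpotent $x\neq0$, call $\lambda$ \emph{optimal} if it minimizes $|\lambda|$ subject to $x\in\g_{\lambda\geq1}$. Let $G_\lambda^\perp$ be the subgroup of codimension one in $G_\lambda$ generated by its derived group and the cocharacters orthogonal to $\lambda$. The next theorem collects results of Kempf, Kirwan and Ness, and the description of optimal cocharacters in characteristic zero; see \cite{Kem78,Tsu08,CP13}.

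\begin{thm}\label{thm_KN}
In any characteristic, optimal cocharacters of $x$ exist and are conjugate. If $x\in\g_{\lambda\geq1}$, then $\lambda$ is optimal if and only if the component of $x$ in $\g_{\lambda=1}$ is semistable for $G_\lambda^\perp$, that is, its orbit closure does not contain $0$. In characteristic zero, if $(x,h,f)$ is an $\mathfrak{sl}_2$-triple, then $h/2$ is optimal.
\end{thm}

\section{Exponentiation and Nilpotency}

\subsection{Elements with $x^{[p]}=0$}

\begin{thm}\label{thm_height}
An element $x\in\g$ satisfies $x^{[p]}=0$ if and only if $x\in\g_{\lambda\geq1}$ for a rational cocharacter $\lambda$ with $\|\lambda\|<p$.
\end{thm}

We begin with a homogeneous case.

\begin{lem}\label{lem_graded}
Let $G$ be semisimple, $\nu\in Y(T)$ and $y\in\g_{\nu=1}$. If $y^{[p]}=0$, then $y\in\g_{\lambda\geq1}$ for some $\lambda$ with $\|\lambda\|<p$.
\end{lem}

\begin{proof}
We first show that for each $\ell\in\g^*$ there is a cocharacter $\mu'$ with
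\begin{equation}\label{eq_mu}
y\in\g_{\mu'\geq1},\qquad\|\mu'\|\leq p,\qquad\ell(\g_{\mu'\geq p})=0.
\end{equation}
Write $h_\nu=d\nu(1)$. Since $[h_\nu,y]=y$, Jacobson's formula gives $(h_\nu+cy)^{[p]}=h_\nu+cy$ for $c\in K$. This element is semisimple, hence conjugate into $\Lie T$ \cite[11.8]{Bor91}. Being fixed by $[p]$, it is conjugate to $h_\mu$ for some $\mu\in Y(T)$. Using the Weyl group and translations by $p$ times the coroots, we may take $\mu$ dominant with $\|\mu\|\leq p$. There are finitely many such $\mu$. So there is one $\mu$ such that, for infinitely many $\epsilon\in K^\times$,
\[
\epsilon h_\nu+y=\Ad(g_\epsilon)(\epsilon h_\mu)\quad\text{with }g_\epsilon\in G(K).
\]

Let $M$ be the reductive group generated by $T$ and the root groups with $p\mid\langle\mu,\alpha\rangle$. It fixes $h_\mu$, and $\g_{\mu\geq p}$ lies in the span $\mathfrak n$ of its positive root spaces. Every linear form on $\Lie M$ vanishes on an $M$-conjugate of $\mathfrak n$. Indeed, in characteristic zero an invariant form identifies it with an element of some Borel subalgebra, and the general case follows by lifting the linear form and specializing the Borel subgroup. After multiplying $g_\epsilon$ by an element of $M$, we may thus assume that $\ell(\Ad(g_\epsilon)\g_{\mu\geq p})=0$. The set
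\[
\{(\epsilon,gP_\mu)\ :\ \epsilon h_\nu+y\in\Ad(g)(\epsilon h_\mu+\g_{\mu\geq1}),\ \ \ell(\Ad(g)\g_{\mu\geq p})=0\}
\]
is closed in $\mathbb A^1\times G/P_\mu$. Its image in $\mathbb A^1$ is closed and infinite, so it contains $0$. This proves \eqref{eq_mu}.

Among the rational cocharacters with $y\in\g_{\lambda\geq1}$ and $\|\lambda\|\leq p$, choose one with $\dim\g_{\lambda\geq p}$ minimal. If this space is nonzero, take $\ell$ nonzero on it and $\mu'$ as in \eqref{eq_mu}. By (F1) we can form $\lambda'=(\lambda+\mu')/2$. Then $y\in\g_{\lambda'\geq1}$ and $\|\lambda'\|\leq p$, while $\g_{\lambda'\geq p}=\g_{\lambda\geq p}\cap\g_{\mu'\geq p}$ is strictly smaller. This contradiction shows that $\|\lambda\|<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_height}]
If $x\in\g_{\lambda\geq1}$, then $x^{[p]}\in\g_{\lambda\geq p}$, which gives one implication. Suppose that $x\neq0$ and $x^{[p]}=0$. Then $x$ is tangent to the unipotent radical of a Borel subgroup $B$ \cite[14.26]{Bor91}. For every maximal torus of $B$, it is a sum of root vectors, and the same roots occur in its image in the Lie algebra of the adjoint group. By (F1) we may therefore assume that $G$ is adjoint. Let $\lambda$ be optimal for $x$. We prove that $\|\lambda\|<p$.

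\emph{Step 1: passing to a closed orbit.}
The component $x_1\in\g_{\lambda=1}$ is a limit of multiples of conjugates of $x$. Choose $y$ with closed $G_\lambda^\perp$-orbit in the closure of $G_\lambda^\perp x_1$. Then $y^{[p]}=0$. By Theorem \ref{thm_KN}, $y$ is semistable and $\lambda$ is optimal for $y$.

Let $J$ be the reduced identity component of the stabilizer of $y$ in $G_\lambda$. It lies in $G_\lambda^\perp$, since otherwise $G_\lambda^\perp y=G_\lambda y$ would contain $K^\times y$. The orbit $G_\lambda^\perp y$ is affine, so $J$ is reductive by Matsushima's criterion \cite{Ric77}. Let $T_0$ be a maximal torus of $J$, let $L=Z_G(T_0)$ with Lie algebra $\mathfrak l$, and take $T$ to contain $T_0$ and $\lambda$. Then $y\in\mathfrak l_{\lambda=1}$. Since $Z_J(T_0)=T_0$, the stabilizer of $y$ in $L_\lambda$ has dimension $\dim T_0$.

\emph{Step 2: integrality.}
Lift $y$ to $\tilde y\in\tilde{\mathfrak l}_{\lambda=1}$, where tildes denote the objects in characteristic zero. By semicontinuity of stabilizer dimensions, the centralizer of $\tilde y$ in $\tilde{\mathfrak l}_{\lambda=0}$ is $\Lie\tilde T_0$, which is central in $\tilde{\mathfrak l}$. The graded Jacobson--Morozov theorem gives a triple $(\tilde y,h,f)$ in $\tilde{\mathfrak l}$ with $h\in\tilde{\mathfrak l}_{\lambda=0}$. The element $h-2\lambda$ centralizes $\tilde y$, so it is central. Hence the centralizer of the triple lies in $\tilde{\mathfrak l}_{\lambda=0}$ and is central as well. In other words, $\tilde y$ is distinguished in $\tilde{\mathfrak l}$.

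Distinguished nilpotent elements are even \cite[Theorem 8.2.3]{CM93}, so $\lambda$ is integral on the roots of $L$. Since $G$ is adjoint, the simple roots of $L$ belong to a basis of the character lattice. Thus some $\nu\in Y(T)$ agrees with $\lambda$ on the roots of $L$, and $y\in\g_{\nu=1}$.

\emph{Step 3: the bound.}
Lemma \ref{lem_graded} gives $\lambda'$ with $y\in\g_{\lambda'\geq1}$ and $\|\lambda'\|<p$. Place $\lambda$ and $\lambda'$ in one torus by (F1), and lift $y$ to an element $\hat y$ of $\tilde\g_{\lambda\geq1}\cap\tilde\g_{\lambda'\geq1}$. By (F2), a shorter cocharacter for $\hat y$ would give one for $y$. So $\lambda$ is optimal for $\hat y$. By Theorem \ref{thm_KN} and $\mathfrak{sl}_2$-theory, $2\|\lambda\|$ is an integer and $(\ad\hat y)^{2\|\lambda\|}\neq0$. On the other hand, $(\ad\hat y)^j=0$ for $j>2\|\lambda'\|$. Hence $\|\lambda\|\leq\|\lambda'\|<p$.
\end{proof}

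\subsection{Exponentiation}\label{subsect_exp}

Let $\lambda\in Y(T)_{\mathbb Q}$ satisfy $\|\lambda\|<p$, and let $U_{\lambda\geq1}$ be the product of the root groups occurring in $\g_{\lambda\geq1}$. We recall the construction of \cite{Ser94} and \cite[\S5]{Sei00}. Over $\mathbb Z_{(p)}$, the Lie algebra $\g_{\lambda\geq1}$ has class less than $p$, so the Campbell--Hausdorff product is defined on it. The map sending $\sum c_\alpha e_\alpha$ to the ordered Campbell--Hausdorff product of the $c_\alpha e_\alpha$ is a triangular automorphism of this affine space. Over $\mathbb Q$, its composite with the exponential is $\prod u_\alpha(c_\alpha)$. The exponential therefore extends to an isomorphism
\[
\varepsilon_\lambda:\g_{\lambda\geq1}\longrightarrow U_{\lambda\geq1}
\]
over $\mathbb Z_{(p)}$. The following properties hold over $\mathbb Q$, hence over $\mathbb Z_{(p)}$ by flatness, and hence over $K$.
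\begin{enumerate}
\item[(E1)] The map $\varepsilon_\lambda$ is tangent to the identity and is a homomorphism for the Campbell--Hausdorff product. In particular, $\varepsilon_\lambda(x+y)=\varepsilon_\lambda(x)\varepsilon_\lambda(y)$ if $[x,y]=0$.
\item[(E2)] The coefficient of $t^j$ in $\Ad\varepsilon_\lambda(tx)$ raises $\lambda$-weights by at least $j$. It thus vanishes for $j\geq2p$.
\item[(E3)] The map $\varepsilon_\lambda$ is $P_\lambda$-equivariant. The maps for different $\lambda$ agree on the intersections of their domains, and they are permuted by $N_G(T)$.
\item[(E4)] For $\mu\in Y(T)$, it sends $\g_{\lambda\geq1}\cap\g_{\mu\geq0}$ into $P_\mu$.
\end{enumerate}

If $x^{[p]}=0$, use Theorem \ref{thm_height} to write $x=\Ad(g)y$ with $y\in\g_{\lambda\geq1}$ for such a $\lambda$, and put $\exp x=g\varepsilon_\lambda(y)g^{-1}$. By (E3) and the decompositions $G=P_\mu N_G(T)P_\lambda$, this is independent of the choices and $G(K)$-equivariant. By (E4) and (F1), every parabolic subgroup $P$ satisfies
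\begin{equation}\label{eq_parab}
x\in\Lie P\ \Longrightarrow\ \exp x\in P.
\end{equation}

\begin{thm}\label{thm_exp}
Let $x^{[p]}=0$. Then $t\mapsto\exp(tx)$ is the only homomorphism $\phi:\Ga\to G$ with $d\phi(1)=x$ and $\deg(\Ad\circ\phi)<2p$.
\end{thm}

\begin{proof}
It has these properties by (E1) and (E2). Let $\phi$ be any such homomorphism. Its image fixes $x$, and so commutes with $\exp(tx)$. Therefore $\phi(t)=\exp(tx)\chi(t^p)$ for a homomorphism $\chi:\Ga\to G$. Write
\[
\Ad\exp(tx)=\sum_{j<2p}B_jt^j,\qquad\Ad\chi(s)=\sum_jA_js^j.
\]
The terms of $\Ad\phi(t)$ whose degree is divisible by $p$ show that $(1+B_ps)\sum A_js^j$ has degree at most one. Hence $A_j=(-B_p)^{j-1}A_1$ for $j\geq1$. If $A_1=0$, then $\chi$ is central and thus trivial.

Suppose that $A_1\neq0$. Choose $\lambda$ for $x$ as in Theorem \ref{thm_height}, and let $A$ be the component of $A_1$ of lowest $\lambda$-weight $w$. Since $A_1\in\ad\g$, we have $w<p$. By (E2), the weights of $A_j$ for $j\geq2$ are at least $w+(j-1)p>jw$. Take $N>0$ with $\nu=N\lambda$ integral. Then
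\[
\lim_{\epsilon\to0}\Ad\big(\nu(\epsilon)\chi(\epsilon^{-Nw}s)\nu(\epsilon)^{-1}\big)=1+sA.
\]
So $A^2=0$, and $1+KA$ is a subgroup of the closed group $\Ad(G)$.

The lines $KA$ with these two properties form a closed $T$-stable subset of $\mathbb P({\rm End}\,\g)$. One of them is therefore fixed by $T$. For this line, $1+KA$ is a one-dimensional connected unipotent subgroup normalized by $T$, hence a root subgroup \cite[14.4]{Bor91}. It follows that $\Ad u_\alpha(1)-1$ is a $T$-eigenvector for some root $\alpha$. But its component of weight $2\alpha$ sends $e_{-\alpha}$ to $\pm e_\alpha$. Its component of weight $\alpha$ is $\ad e_\alpha$, which is also nonzero, because $\alpha$ and $\alpha^\vee$ are not both divisible by $p$. This is a contradiction.
\end{proof}

\subsection{Nilpotency}\label{subsect_nil}

We return to a group $G$ over $k$.

\begin{defn}\label{defn_exponent}
Let $E$ be a $G$-bundle and $M$ a vector bundle on a reduced $k$-scheme. A linear map $\eta:M\to E(\g)$ has \emph{exponent $<p$} if there is a homomorphism of group schemes $\phi:M\to\Aut(E)$ such that $d\phi=\eta$ and $\Ad\circ\phi$ has degree less than $2p$ along the fibers of $M$.
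\end{defn}

In this case $\eta(v)^{[p]}=0$, and Theorem \ref{thm_exp} gives $\phi(v)=\exp\eta(v)$ at every geometric point. So $\phi$ is unique, and we denote it by $\exp_\eta$. The condition is \'etale local, and it is preserved by pullback and by composition with linear maps into $M$. A tuple $(\eta_1,\dots,\eta_n)$ in $\g(A)=\g\otimes A$ is regarded as a linear map from $A^n$.

\begin{defn}
The category $\HIG_{<p}(X'/S,G)$ consists of the $G$-Higgs bundles for which $\theta$ has exponent $<p$. The category $\MIC_{<p}(X/S,G)$ consists of the flat $G$-bundles for which $\psi$ has exponent $<p$ and $\exp_\psi$ is horizontal.
\end{defn}

Here $F^*T_{X'}$ carries $\nabla^{can}$. In a frame pulled back from $X'$, horizontality means that the coefficients of the polynomial $\exp_\psi(v)$ are horizontal endomorphisms.

\begin{lem}\label{lem_generic}
On a normal variety with function field $K$, a map $\eta$ has exponent $<p$ as soon as it does over a finite separable extension of $K$.
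\end{lem}

\begin{proof}
By uniqueness and Galois descent, $\exp_\eta$ exists over $K$. We may assume that $\eta=(\eta_i)$ is a tuple over a normal domain $A$. It remains to show that $\exp(t\eta_i)$ has coefficients in $A$. Let $\mathcal O\supset A$ be a valuation ring of $\overline K$. By Theorem \ref{thm_height} and (F2), $\eta_i=\Ad(g)y$ with $g\in G(\mathcal O)$, $y\in\g_{\lambda\geq1}(\mathcal O)$ and $\|\lambda\|<p$. So $\exp(t\eta_i)=g\varepsilon_\lambda(ty)g^{-1}$ has coefficients in $\mathcal O$. These coefficients are thus integral over $A$, and they lie in $K$.
\end{proof}

The definitions simplify when $p$ is \emph{separably good}, that is, good and prime to the order of the fundamental group of the derived group. The first assertion below is essentially due to Sobaje \cite{Sob18}.

\begin{prop}\label{prop_good}
If $p$ is separably good, then $\exp$ is a morphism on the reduced variety $\{x^{[p]}=0\}$. Consequently, exponent $<p$ can be tested at geometric points, and $\exp_\psi$ is automatically horizontal. On a curve, the condition is just $\theta(v)^{[p]}=0$, respectively $\psi(v)^{[p]}=0$.
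\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed. The simply connected cover of the derived group is \'etale, so we may also assume that $G$ is simple and simply connected. In type $A$, Theorem \ref{thm_exp} identifies $\exp$ with the truncated exponential series. In the other types there is an equivariant morphism $\beta:G\to\g$ which sends $1$ to $0$ and is \'etale there \cite[\S9.3]{BR85}.

The map $\beta\circ\varepsilon_\lambda$ is $T$-equivariant, so its degree is at most $\|\lambda\|<p$. Hence $\beta(\exp tx)$ is determined by $\exp(tx)$ modulo $t^p$, which is $\sum_{j<p}t^jx^j/j!$ in a faithful representation. The coefficients of $\beta(\exp tx)$ are therefore regular functions of $x$. Since $\beta$ is \'etale at $1$, so are those of $\exp(tx)$. The degree in $t$ is bounded, because there are finitely many maps $\varepsilon_\lambda$. Thus $\exp$ is a morphism. The consequences follow by taking $\phi=\exp\circ\,\eta$, since an equivariant morphism carries horizontal sections to horizontal sections.
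\end{proof}

\begin{exmp}\label{exmp_compare}
(1) Let $G=\GL_n$, so that $\exp_\theta(v)=\sum_{j<p}\theta(v)^j/j!$. The multilinear term of $\exp_\theta(v_1+\dots+v_p)=\prod\exp_\theta(v_i)$ gives $\theta(v_1)\cdots\theta(v_p)=0$. Conversely, this vanishing makes the truncated series a homomorphism of the required degree. We recover the condition of Ogus--Vologodsky.

(2) Let $p$ be good, and let $\mathfrak u$ be the Lie algebra of the unipotent radical of a parabolic subgroup. Then $\mathfrak u=\g_{\lambda\geq1}$ for a sum $\lambda$ of fundamental coweights, and the class of the radical is $\|\lambda\|$ \cite[\S4]{McN02}. By (E1) and (E2), the Higgs bundles of exponent $\leq p-1$ in the sense of \cite{SSW24} have exponent $<p$. If $p$ is separably good, so do their flat bundles. The inclusion is strict already for $\GL_2$. On $\mathbb A^2$ the field $\left(\begin{smallmatrix}ab&-a^2\\b^2&-ab\end{smallmatrix}\right)da$ has square zero, but it preserves no line subbundle near the origin.

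(3) For all $G$ and $p$, the field $x\otimes\omega$ on the trivial bundle has exponent $<p$ whenever $x\in\g$ satisfies $x^{[p]}=0$ and $\omega$ is a one-form. In contrast, no proper parabolic subgroup of $E_8$ has a unipotent radical of class less than two.

(4) Horizontality cannot be dropped in general, even for good $p$. Let $G={\rm PGL}_2$, $p=2$, $X=\Spec k[a]$ and $N=\left(\begin{smallmatrix}a&1\\a^2&a\end{smallmatrix}\right)$. The connection $d+aN\,da$ has $p$-curvature $N$ modulo scalars, and $\exp(tN)=1+tN$. The covariant logarithmic derivative of $1+tN$ is $t^2N\,da\neq0$.
\end{exmp}

\section{Nilpotent $G$-Higgs Bundles and Nilpotent Flat $G$-Bundles}\label{sect_corr}

A \emph{lifted family} is a smooth morphism $X\to S$ of smooth $k$-schemes, with a smooth $W_2(k)$-lifting $\tilde S$ of $S$ and smooth liftings $\tilde X$, $\tilde X'$ over $\tilde S$. A morphism of lifted families is a morphism $f:X_1/S_1\to X/S$ together with liftings $\tilde f$ and $\tilde f'$ of $f$ and $f'$ over a map $\tilde S_1\to\tilde S$. When $S=\Spec k$, a lifting of $X$ gives a lifted family.

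\begin{thm}\label{thm_main}
For every lifted family there is an equivalence
\[
C^{-1}:\HIG_{<p}(X'/S,G)\longrightarrow\MIC_{<p}(X/S,G),
\]
compatible with pullback along morphisms of lifted families. It sends $(E,0)$ to $(F^*E,\nabla^{can})$. The bundle $C^{-1}(E,\theta)$ with its $p$-curvature is locally isomorphic to $(F^*E,-F^*\theta)$.
\end{thm}

\subsection{Exponential twisting}

The local liftings $u:\tilde X\to\tilde X'$ of $F$ form a torsor under $F^*T_{X'}$, whose action we write as $u+ph$. The section $\zeta_u=du/p$ of $F^*T_{X'}\otimes\Omega_X$ satisfies $\zeta_{u+ph}=\zeta_u+\nabla^{can}h$ \cite[\S2]{DI87}.

Let $(V,\nabla)$ be a flat bundle with $p$-curvature $\psi$, and let $\Phi:F^*T_{X'}\to\Aut(V)$ be a horizontal homomorphism. The structure group may here be any smooth affine group. Put $\eta=d\Phi$ and $\nabla_u=\nabla+\eta(\zeta_u)$.

\begin{lem}\label{lem_twist}
We have $\Phi(h)^{-1}\circ\nabla_u\circ\Phi(h)=\nabla_{u+ph}$. The connection $\nabla_u$ is integrable with $p$-curvature $\psi-\eta$, and $\Phi$ is horizontal for it.
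\end{lem}

\begin{proof}
Choose coordinates $x_i$ on $X/S$, and use the corresponding frame of $F^*T_{X'}$. The coefficients of $\Phi(v)$, which include the $\eta_i$, are horizontal. They commute with one another and with $\psi$. In particular, they are horizontal for $\nabla_u$. As $\Phi$ is a homomorphism, $\partial\Phi/\partial v_i=\Phi\eta_i$ and $\eta_i^p=0$. Thus $\Phi(h)^{-1}\nabla_u(\Phi(h))=\sum\eta_i\,dh_i$, which is the first assertion.

It now suffices to treat the lifting $u^*x_i'=x_i^p$. Then $\nabla_u(\partial_i)=\nabla(\partial_i)+x_i^{p-1}\eta_i$. These operators commute, and Jacobson's formula gives
\[
\nabla_u(\partial_i)^p=\nabla(\partial_i)^p+x_i^{p(p-1)}\eta_i^p+\partial_i^{p-1}(x_i^{p-1})\eta_i=\psi_i-\eta_i.\qedhere
\]
\end{proof}

Since $\Phi$ is a homomorphism, the isomorphisms $\Phi(h)$ satisfy the cocycle condition. They glue the $(V,\nabla_u)$ to a flat bundle $(V,\nabla)^\Phi$. This bundle again carries $\Phi$, and its $p$-curvature is $\psi-d\Phi$. Twisting once more by $\Phi^{-1}$ cancels both the connection forms and the gluing maps. Hence, canonically,
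\begin{equation}\label{eq_untwist}
\big((V,\nabla)^{\Phi}\big)^{\Phi^{-1}}=(V,\nabla).
\end{equation}

\subsection{Inverse Cartier transform and Cartier transform}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For $(E,\theta)$ of exponent $<p$, put $\Phi=F^*\exp_\theta$ and
\[
C^{-1}(E,\theta)=(F^*E,\nabla^{can})^\Phi.
\]
The $p$-curvature is $-d\Phi$, and its exponential is the horizontal homomorphism $\Phi^{-1}$. So $C^{-1}(E,\theta)$ has exponent $<p$.

Conversely, let $(V,\nabla)$ have exponent $<p$. Then $(V,\nabla)^{\exp_\psi}$ has zero $p$-curvature and carries the horizontal homomorphism $\exp_\psi^{-1}$. By Cartier descent these come from a $G$-bundle $E$ on $X'$ and a homomorphism $\phi:T_{X'}\to\Aut(E)$, and $\Ad\circ\phi$ has degree less than $2p$. Put $C(V,\nabla)=(E,d\phi)$. Both constructions are functors because exponentials are unique. They are quasi-inverse by \eqref{eq_untwist}.

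Finally, let $f$ be a morphism of lifted families. The same formulas attach a connection on $f^*F^*E$ to every local lifting $u:\tilde X_1\to\tilde X'$ of $F\circ f$, and they give a transitive system of isomorphisms between these connections. The liftings $u_X\circ\tilde f$ compute $f^*C^{-1}(E,\theta)$, and the liftings $\tilde f'\circ u_{X_1}$ compute $C^{-1}f'^*(E,\theta)$. This identifies the two flat bundles. Transitivity gives compatibility with composition.
\end{proof}

On the objects of Example \ref{exmp_compare}(2), this is the inverse Cartier transform of \cite{SSW24}.

\subsection{Stability condition}

\begin{thm}\label{thm_stab}
If $X$ is projective over $k$, then $(E,\theta)$ is $R$-semistable (resp.\ $R$-stable) if and only if $C^{-1}(E,\theta)$ is.
\end{thm}

\begin{proof}
Let $E_P$ be a $\theta$-compatible parabolic reduction over an open subset. By \eqref{eq_parab} and reducedness, $\exp_\theta$ takes values in $\Aut(E_P)$. Twisting $F^*E_P$ gives a $\nabla$-compatible reduction of $C^{-1}(E,\theta)$. Conversely, a $\nabla$-compatible reduction is compatible with $\psi$, hence with $\exp_\psi$, and so it can be twisted and descended. By \eqref{eq_untwist} we obtain a bijection $\sigma\leftrightarrow\varsigma$ between compatible reductions.

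A character $\chi$ of $P$ kills $\exp_\theta$, since a vector group over a reduced base has no nontrivial characters. Hence $L(\varsigma,\chi)=F^*L(\sigma,\chi)$ and $\deg L(\varsigma,\chi)=p\deg L(\sigma,\chi)$.
\end{proof}

\section{Logarithmic $G$-Higgs Bundles and Flat $G$-Bundles on Root Stacks}

Let $X$ be smooth over $k$, and let $D=\sum_{i=1}^rD_i$ be a normal crossing divisor with smooth components. Let $\sigma_i$ be the canonical section of $\mathcal O(D_i)$. For positive integers $\boldsymbol d=(d_i)$, put
\[
Y_{\boldsymbol d}=\{(x,y,w)\ :\ x\in X,\ \ y_i\in\mathcal O(D_i)|_x\setminus\{0\},\ \ w\in\mathbb A^r,\ \ w_i^{d_i}y_i=\sigma_i(x)\}.
\]
The torus $\mathbb T=\mathbb G_m^r$ acts by $(y_i,w_i)\mapsto(t_i^{-d_i}y_i,t_iw_i)$, and the root stack is $\mathscr X_{\boldsymbol d}=[Y_{\boldsymbol d}/\mathbb T]$.

The map $w:Y_{\boldsymbol d}\to\mathbb A^r$ is smooth, and its sheaf of differentials is the pullback of $\Omega_X(\log D)$. Indeed, take coordinates near a point of $X$ in which the components through that point are $\{x_i=0\}$. The corresponding $y_i$ and the remaining $x_j$ are relative coordinates, and $d\log x_i=d\log y_i$.

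A \emph{logarithmic $G$-Higgs bundle} (resp.\ \emph{logarithmic flat $G$-bundle}) on $\mathscr X_{\boldsymbol d}$ is a $\mathbb T$-equivariant $G$-Higgs bundle (resp.\ flat $G$-bundle) on $Y_{\boldsymbol d}/\mathbb A^r$. For $d_i$ prime to $p$ these are the usual notions. Exponent $<p$ is defined on $Y_{\boldsymbol d}$, and by Lemma \ref{lem_generic} it can be tested over $X\setminus D$. Stability is defined as before, the degree of a line bundle being computed from a power that descends to $X$. We write $Y'_{p\boldsymbol d}$ and $\mathscr X'_{p\boldsymbol d}$ for the objects attached to $(X',D')$ and the integers $pd_i$.

\begin{thm}\label{thm_log}
A $W_2(k)$-lifting of $(X,D)$ determines an equivalence
\[
\HIG_{<p}(\mathscr X'_{p\boldsymbol d,\log}/k,G)\simeq\MIC_{<p}(\mathscr X_{\boldsymbol d,\log}/k,G).
\]
If $X$ is projective, it preserves $R$-semistability and $R$-stability.
\end{thm}

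\begin{proof}
Base change along the Frobenius of $\mathbb A^r$ turns the equations of $Y_{\boldsymbol d}$ into $w_i^{pd_i}y_i'=\sigma_i'$. So the Frobenius twist of $Y_{\boldsymbol d}/\mathbb A^r$ is $Y'_{p\boldsymbol d}$, with its given $\mathbb T$-action. The lifting of $(X,D)$ lifts both schemes and both actions. Thus $\mathbb T^n\times Y_{\boldsymbol d}$ is a lifted family over $\mathbb T^n\times\mathbb A^r$, and the action, multiplication and projection maps are morphisms of lifted families. Theorem \ref{thm_main} for $n=0,1,2$ gives the equivalence on equivariant objects.

The bijection of reductions in the proof of Theorem \ref{thm_stab} is canonical, so it matches equivariant reductions. The line bundles correspond by pullback along $\mathscr X_{\boldsymbol d}\to\mathscr X'_{p\boldsymbol d}$. This map covers $F:X\to X'$, and so multiplies degrees by $p$.
\end{proof}

\begin{rem}
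The Frobenius lifting attached to the coordinates above is $\mathbb T$-equivariant. It identifies $V$ with $F^*E$ locally on $X$. If $\mathbb T$ acts on $E$ through cocharacters $\nu_i$, the parahoric weights $\nu_i/pd_i$ of $E$ therefore become the weights $\nu_i/d_i$ of $V$.

Suppose that the $d_i$ are prime to $p$. For $\delta=x_i\partial/\partial x_i$, the identification gives $\nabla^{can}(\delta)=\nabla(\delta)+\psi(\delta)=\nabla(\delta)^p$. The residues of $\nabla^{can}$ are thus the $p$-th powers of those of $\nabla$, and they equal their own $p$-th powers. So $\nabla$ has nilpotent residues if and only if $\nabla^{can}$ has no poles. By ordinary Cartier descent, this means that $E$ comes from $\mathscr X'_{\boldsymbol d}$. This is the situation treated in \cite[\S\S4--5]{SSW24}, where it is also translated into the language of logahoric torsors.
\end{rem}

\section{Optimality of the Nilpotency Condition}

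In this section $k$ is algebraically closed.

\subsection{Ranges and inverse Cartier transforms}

\begin{defn}\label{defn_range}
A \emph{range} $\mathcal R$ assigns to each smooth $k$-algebra $A$ a set $\mathcal R(A)$ of finite commuting tuples in $\g(A)$, subject to the following conditions.
\begin{enumerate}
\item[(R1)] Membership is preserved by $k$-algebra homomorphisms and by $\Ad G(A)$.
\item[(R2)] A finite tuple of $A$-linear combinations of the entries of a member is a member.
\item[(R3)] If $A$ is a domain and $0\neq f\in A$, a tuple over $A$ that lies in $\mathcal R(A[1/f])$ lies in $\mathcal R(A)$.
\end{enumerate}
A Higgs bundle belongs to $\HIG_{\mathcal R}$ if, \'etale locally, the components of its field form a member of $\mathcal R$.
\end{defn}

The nilpotent commuting tuples form a range, and so do the commuting tuples killed by $[p]$. The tuples of exponent $<p$ form a range by Lemma \ref{lem_generic}.

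\begin{defn}\label{defn_transform}
Consider the category of pairs $(U,S)$, with $U$ \'etale over $X$ and $S$ smooth and affine over $k$. An \emph{inverse Cartier transform for $\mathcal R$ on $X$} is a morphism of fibered categories over it,
\[
\HIG_{\mathcal R}(U'\times S/S,G)\longrightarrow\{\text{flat $G$-bundles on }U\times S/S\},\qquad(E,\theta)\mapsto(V,\nabla),
\]
such that
\begin{enumerate}
\item[(T1)] its restriction to zero Higgs fields is isomorphic to $E\mapsto(F^*E,\nabla^{can})$;
\item[(T2)] $(V,\psi)$ is isomorphic to $(F^*E,-F^*\theta)$ \'etale locally on $U\times S$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm_opt}
There is a smooth projective surface $X_0$ over $k$, liftable to $W(k)$, such that for every connected reductive $G$ and every range $\mathcal R$ the following are equivalent:
\begin{enumerate}
\item all members of $\mathcal R$ have exponent $<p$;
\item $\mathcal R$ admits an inverse Cartier transform on every $W_2(k)$-liftable smooth variety;
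\item $\mathcal R$ admits an inverse Cartier transform on $X_0$.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(2) follows from Theorem \ref{thm_main}. A lifting of $X$ lifts every $U$ canonically, and if we twist using Frobenius liftings of $U$, then no lifting of $S$ enters. The implication (2)$\Rightarrow$(3) is trivial. We now construct $X_0$ and prove (3)$\Rightarrow$(1).

\subsection{The surface}

Put $q=p^4$ and $m=p^3$, so that $4p\leq m<q-1$. Consider the Lubin--Tate formal group over $W(\Fq)$ with $[p](z)=pz+z^q$. Teichm\"uller elements act on $z$ by multiplication, so the group law is additive modulo terms of degree $q$. The kernel $H$ of $[p]$ is a finite flat scheme of $\Fq$-vector spaces, with special fiber $\Spec k[z]/(z^q)$. Let
\[
\Gamma=H^2\rtimes\GL_2(\Fq).
\]
By a theorem of Raynaud, a finite locally free group scheme over a local ring acts freely on a flat relative complete intersection surface in some projective space, with smooth projective quotient \cite[Th\'eor\`eme 4.2.3]{Ray79}; see also \cite[Theorem 4.1.1]{CZ22}. Apply this to $\Gamma$ over $W(k)$, and let $Y$ be the special fiber of the complete intersection. Working from now on over $k$, put
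\[
X_0=Y/\Gamma,\qquad U=Y/H^2.
\]
Then $X_0$ lifts to $W(k)$, and $U\to X_0$ is a connected \'etale cover with group $\GL_2(\Fq)$. As $Y$ is a complete intersection surface, we have $H^0(Y,\mathcal O)=k$, $H^0(Y,\mathcal O(-1))=0$, and $H^1(Y,\mathcal O(j))=0$ for all $j$.

Let $z_1,z_2$ be the coordinates on $H^2$, and put $\tau_i=z_i^p$. Monomials of degree at least $2q$ in two variables vanish modulo the $q$-th powers of the variables. Hence $\tau=(\tau_1,\tau_2):H^2\to\Ga^2$ is a homomorphism, and $\tau\circ\gamma=\gamma^{(p)}\tau$ for $\gamma\in\GL_2(\Fq)$, where $\gamma^{(p)}=(\gamma_{ij}^p)$.

\begin{lem}\label{lem_forms}
The space $H^0(U,\Omega_U)$ has a basis $\omega_1,\omega_2$ with $\gamma^*\omega_i=\sum_j\gamma_{ij}\omega_j$.
\end{lem}

\begin{proof}
Pushing out the torsor $\pi:Y\to U$ gives a map ${\rm Hom}(H^2,\alpha_p)\to H^1(U,\alpha_p)$. It is injective because $H^0(Y,\mathcal O)=k$. Sending the torsor with local equation $y^p=f$ to $df$ embeds $H^1(U,\alpha_p)$ in $H^0(U,\Omega_U)$ \cite[III.4.14]{Mil80}. The composite is $p$-linear and equivariant. So the homomorphisms $z_i^{q/p}$ give independent forms $\omega_i$ that transform as stated.

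For the upper bound, use the triangle $\pi^*\Omega_U\to L_Y\to L_{Y/U}$ of cotangent complexes. By the conormal and Euler sequences, $L_Y$ is represented by a complex
\[
\textstyle\bigoplus_j\mathcal O(-a_j)\longrightarrow\mathcal O(-1)^{N+1}\longrightarrow\mathcal O
\]
in degrees $-1,0,1$. Hence $H^0(Y,L_Y)=0$. The complex $L_{Y/U}$ is the tensor product of $\mathcal O_Y$ with the co-Lie complex of $H^2$, whose cohomology is $k^2$ in each of the degrees $-1$ and $0$. So $H^{-1}(Y,L_{Y/U})=k^2$ surjects onto $H^0(Y,\pi^*\Omega_U)$, and the latter contains $H^0(U,\Omega_U)$.
\end{proof}

The Frobenius twists $\omega_i'$ on $U'$ transform by $\gamma^{(p)}$, just as the $\tau_i$ do.

\subsection{Recovering the exponential}

Fix an inverse Cartier transform for $\mathcal R$ on $X_0$. For a pair $\theta=(\theta_1,\theta_2)\in\mathcal R(A)$, let $V_\theta$ be the transform of the trivial bundle on $U'\times\Spec A$ with Higgs field $\theta_1\omega_1'+\theta_2\omega_2'$. Its formation commutes with base change. There are compatible isomorphisms
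\[
V_\theta\cong V_{\Ad(g)\theta}\quad(g\in G(A)),\qquad\gamma^*V_\theta\cong V_{\theta\circ\gamma^{(p)}}\quad(\gamma\in\GL_2(\Fq)).
\]
By (T1), $V_0$ is the trivial flat bundle, and for $\theta=0$ these isomorphisms are the obvious ones.

Let $\widehat V$ be the restriction of $V_{(s_1\theta_1,s_2\theta_2)}$ to $A_m=A[s_1,s_2]/(s_1,s_2)^m$. The diagonal subgroup $\Delta\subset\GL_2(\Fq)$ acts on $U$. We let it act on the $s_i$ so that the forms $s_i\omega_i'$ are invariant. Then $\widehat V$ is $\Delta$-equivariant.

Pull the underlying bundle back to $Y$. We claim that it has a unique trivialization which is invariant under the scalars $\Fq^\times\subset\Delta$ and extends the given one at $s=0$. Indeed, since $H^1(Y,\mathcal O)=0$ and $H^0(Y,\mathcal O)=k$, the extensions of a trivialization from order $j-1$ to order $j$ form a torsor under $\g(A)\otimes{\rm Sym}^j\langle s_1,s_2\rangle$. For $0<j<m$, the group $\Fq^\times$ acts on this space by a nontrivial character. Its order is prime to $p$, so the torsor has exactly one fixed point.

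By uniqueness, this trivialization is compatible with base change, with $G(A)$ and with $\Delta$. As $H^0(Y,\mathcal O)=k$, the descent datum along $Y\to U$ becomes a $\Delta$-invariant homomorphism $\rho:H^2\to G$ over $A_m$, trivial at $s=0$.

\begin{lem}\label{lem_jet}
There is a unique $\Phi_\theta\in G(A[v_1,v_2]/(v)^m)$ with $\rho=\Phi_\theta(s_1\tau_1,s_2\tau_2)$. It has the following properties.
\begin{enumerate}
\item $\Phi_\theta(v+w)=\Phi_\theta(v)\Phi_\theta(w)$ modulo $(v,w)^m$.
\item The element $\varphi_{\theta_1}(t):=\Phi_\theta(t,0)$ depends only on $\theta_1$. The assignment $x\mapsto\varphi_x$ commutes with base change and conjugation, and $\varphi_{ax}(t)=\varphi_x(at)$ for $a\in A$.
\item $\Phi_\theta(tv)=\varphi_{\theta(v)}(t)$ for $v\in\Fq^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand $\rho(z_1,0)-1$ in a faithful representation. A monomial $z_1^is_1^js_2^l$ in it has $i<q$ and $0<j+l<m$. Invariance under $\Delta$ gives $pl\equiv0$ and $i\equiv pj$ modulo $q-1$. So $l=0$ and $i=pj$, and $\rho(z_1,0)$ is a polynomial in $s_1\tau_1$. Likewise $\rho(0,z_2)$ is a polynomial in $s_2\tau_2$, and $\rho$ is their product. Since $\tau_i^j\neq0$ for $j<m$, the substitution $v_i=s_i\tau_i$ is injective on $A[v]/(v)^m$. The same holds in two sets of variables. This gives $\Phi_\theta$ and (1).

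Setting $s_2=0$ shows that $\Phi_\theta(t,0)$ is computed from $V_{(s_1\theta_1,0)}$. The rest of (2) follows from the uniqueness of the trivialization, using the base change $s_1\mapsto as_1$ for the last formula.

Now set $s_1=s_2=s$. Since scalars are central, the isomorphism $\gamma^*V_{s\theta}\cong V_{s\theta\circ\gamma^{(p)}}$ respects the invariant trivializations. Hence $\Phi_{\theta\circ\gamma^{(p)}}(v)=\Phi_\theta(\gamma^{(p)}v)$. For $v\neq0$, statement (3) follows by taking $\gamma^{(p)}$ with first column $v$. For $v=0$ both sides equal $1$.
\end{proof}

Let $\eta=(\eta_1,\eta_2)$ be the linear term of $\Phi_\theta$. By (1), the coefficient $c_j$ of $t^j$ in $\varphi_{\theta_i}(t)$ satisfies $j!\,c_j=\eta_i^j$ for $j<m$. In particular, $\eta_i^{[p]}=0$.

\begin{lem}\label{lem_linear}
Let $A$ be a domain. Over a finite separable extension of its fraction field, $\theta$ is conjugate to $(b_1\eta_1,b_2\eta_2)$ for some $b_1,b_2\in k$.
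\end{lem}

\begin{proof}
Modulo $(s)^2$, the flat bundle $\widehat V$ is a first order deformation of the trivial one. It is classified by $s_1\kappa_1+s_2\kappa_2$ with $\kappa_i\in H^1_{dR}(U)\otimes_k\g(A)$. By equivariance, $\Delta$ acts on $\kappa_i$ through the character $\gamma\mapsto\gamma_{ii}^p$. This character does not occur in $H^0(U,\Omega_U)$, by Lemma \ref{lem_forms}. So its eigenspace in $H^1_{dR}(U)$ injects into $H^1(U,\mathcal O)$.

The image of $\kappa_i$ in $H^1(U,\mathcal O)\otimes\g(A)$ is $[\tau_i]\otimes\eta_i$, where $[\tau_i]$ is the class of the pushout of $Y$ by $\tau_i$. Therefore $\kappa_i=\xi_i\otimes\eta_i$ for some $\xi_i\in H^1_{dR}(U)$. To first order, the $p$-curvature is obtained by applying the negative of the Cartier operator to the connection form. Hence
\[
\psi\equiv s_1\eta_1F^*\varpi_1+s_2\eta_2F^*\varpi_2\pmod{(s)^2}
\]
for some one-forms $\varpi_i$ on $U'$.

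Choose a $k$-point of $U$ at which neither $F^*\omega_1'$ nor $F^*\omega_2'$ vanishes. Apply (T2) at this point, over the generic point of $\Spec A$ and near $s=0$. Comparing the coefficients of $s_1$ and $s_2$, we get one element $g$, over a finite separable extension, such that $-\theta_i\otimes F^*\omega_i'=\Ad(g)\eta_i\otimes F^*\varpi_i$ at the chosen point for $i=1,2$. Evaluating each equation on a suitable vector proves the lemma.
\end{proof}

\begin{lem}\label{lem_identify}
Let $(x)\in\mathcal R(k)$, and let $y$ be the linear term of $\varphi_x$. Then $\varphi_x(t)\equiv\exp(ty)$ modulo $t^m$.
\end{lem}

\begin{proof}
By Lemma \ref{lem_linear}, $x$ is conjugate to a multiple of $y$. So $x^{[p]}=0$, and Theorem \ref{thm_height} gives $\lambda$ with $x\in\g_{\lambda\geq1}$ and $\|\lambda\|<p$. Choose $T$ containing $\lambda$, and $N>0$ with $\nu=N\lambda$ integral. The element
\[
x_\epsilon=\epsilon^{-N}\Ad(\nu(\epsilon))x
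\]
lies in $\g(k[\epsilon])$. It belongs to $\mathcal R(k[\epsilon^{\pm1}])$ by (R1) and (R2), and hence to $\mathcal R(k[\epsilon])$ by (R3). By Lemma \ref{lem_jet}(2),
\[
\varphi_{x_\epsilon}(t)=\nu(\epsilon)\,\varphi_x(\epsilon^{-N}t)\,\nu(\epsilon)^{-1},
\]
so the right side has no pole at $\epsilon=0$.

Both $\varphi_x$ and $\varphi_{x_\epsilon}$ lie in the big cell, because they equal $1$ at $t=0$. The absence of poles forces the torus coordinate of $\varphi_x$ to be $1$, and its root coordinates with $\langle\lambda,\alpha\rangle<1$ to be $0$. Thus $\varphi_x(t)=\varepsilon_\lambda(\sum_{0<j<m}y_jt^j)$ with $y_j\in\g_{\lambda\geq1}$ and $y_1=y$. Since $\varepsilon_\lambda$ is a $T$-equivariant closed immersion, the absence of poles also gives $y_j\in\g_{\lambda\geq j}$. So $y_j=0$ for $j\geq p$. Finally, $\varphi_x(t)$ and $\varepsilon_\lambda(ty)$ both equal $\sum_{j<p}t^jy^j/j!$ modulo $t^p$. Hence $y_j=0$ for $1<j<p$ as well.
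\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_opt}]
It remains to prove (3)$\Rightarrow$(1). We may assume that $A$ is a domain, with fraction field $K$. First let $\theta\in\mathcal R(A)$ be a pair, with $\eta$ as above, and put $\phi_i(t)=\exp(t\eta_i)$ over $\overline K$.

The $\phi_i$ are defined over a finitely generated $A$-subalgebra of $\overline K$. By Theorem \ref{thm_exp}, they specialize to exponentials at all its $k$-points. So Lemma \ref{lem_identify} gives $\phi_i\equiv\varphi_{\theta_i}$ modulo $t^m$. As $\Ad\phi_i$ has degree less than $m$, it is defined over $A$.

It follows that $\phi_i$ is defined over $K$. Indeed, $G\to\Ad(G)$ is a torsor under the center, which is diagonalizable \cite[\S3.3]{Con14}. A torsor on $\mathbb A^1_K$ under a diagonalizable group, with a given rational point over $0$, has a section through that point. This section is unique, also over $\overline K$.

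By Lemma \ref{lem_jet}(1), $\Ad(\phi_1(t))\eta_2\equiv\eta_2$ modulo $t^{m-1}$. For degree reasons this is an equality, so $\phi_1$ and $\phi_2$ commute. Thus $\phi(v)=\phi_1(v_1)\phi_2(v_2)$ is a homomorphism over $K$ with differential $\eta$. It is congruent to $\Phi_\theta$ modulo $(v)^m$, and $\Ad\phi$ has degree at most $4p-2<m$.

Consider the homogeneous component of $\Ad\phi$ of degree $j$, where $2p\leq j<m$. By Lemmas \ref{lem_jet}(3) and \ref{lem_identify}, it vanishes on $\Fq^2$ at every $k$-point of $\Spec A$. Since $j<q$, it is zero. So $\eta$ has exponent $<p$ over $K$. By Lemmas \ref{lem_linear} and \ref{lem_generic}, $\theta$ has exponent $<p$ over $A$.

Now let $\theta=(\theta_1,\dots,\theta_n)$ be any member of $\mathcal R(A)$. By (R2) and the case of pairs, each $\exp(t\theta_i)$ is defined over $A$, and at every $k$-point the map $\exp$ is additive on the span of the $\theta_i$. So $\phi(v)=\prod_i\exp(v_i\theta_i)$ equals $\exp\theta(v)$ at all $k$-points. It is therefore a homomorphism with $d\phi=\theta$ and $\deg(\Ad\circ\phi)<2p$.
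\end{proof}

\begin{thebibliography}{CLNP03}

\bibitem[Bar25]{Bar25} M.~Barz, \emph{Logarithmic de Rham stacks and non-abelian Hodge theory}, arXiv:2512.04300.

\bibitem[BDP17]{BDP17} V.~Balaji, P.~Deligne, and A.~J. Parameswaran, \emph{On complete reducibility in characteristic $p$}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017), Art.~3.

\bibitem[Bor91]{Bor91} A.~Borel, \emph{Linear algebraic groups}, second ed., Springer, 1991.

\bibitem[BR85]{BR85} P.~Bardsley and R.~W. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. \textbf{51} (1985), 295--317.

\bibitem[CLNP03]{CLNP03} J.~Carlson, Z.~Lin, D.~Nakano, and B.~Parshall, \emph{The restricted nullcone}, Contemp. Math. \textbf{325} (2003), 51--75.

\bibitem[CM93]{CM93} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

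\bibitem[Con14]{Con14} B.~Conrad, \emph{Reductive group schemes}, Autour des sch\'emas en groupes I, Panor. Synth\`eses 42/43, 2014.

\bibitem[CP13]{CP13} M.~Clarke and A.~Premet, \emph{The Hesselink stratification of nullcones and base change}, Invent. Math. \textbf{191} (2013), 631--669.

\bibitem[CZ15]{CZ15} T.~H. Chen and X.~Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. \textbf{25} (2015), 1706--1733.

\bibitem[CZ22]{CZ22} S.~Cotner and B.~Zavyalov, \emph{Lefschetz theorems in flat cohomology and applications}, arXiv:2204.06121.

\bibitem[DI87]{DI87} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

\bibitem[HQS24]{HQS24} P.~Huang, Y.~Qin, and H.~Sun, \emph{Rigid $G$-connections and nilpotency of $p$-curvatures}, arXiv:2410.09929.

\bibitem[Kat70]{Kat70} N.~Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

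\bibitem[Kem78]{Kem78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem[LSZ15]{LSZ15} G.~Lan, M.~Sheng, and K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. \textbf{22} (2015), 859--879.

\bibitem[McN02]{McN02} G.~McNinch, \emph{Abelian unipotent subgroups of reductive groups}, J. Pure Appl. Algebra \textbf{167} (2002), 269--300.

\bibitem[Mil80]{Mil80} J.~S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[OV07]{OV07} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007), 1--138.

\bibitem[Pet23]{Pet23} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, preprint, 2023.

\bibitem[Ray79]{Ray79} M.~Raynaud, \emph{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque \textbf{64} (1979), 87--148.

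\bibitem[Ric77]{Ric77} R.~W. Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. \textbf{9} (1977), 38--41.

\bibitem[Sei00]{Sei00} G.~Seitz, \emph{Unipotent elements, tilting modules, and saturation}, Invent. Math. \textbf{141} (2000), 467--502.

\bibitem[Ser94]{Ser94} J.-P. Serre, \emph{Sur la semi-simplicit\'e des produits tensoriels de repr\'esentations de groupes}, Invent. Math. \textbf{116} (1994), 513--530.

\bibitem[Ser98]{Ser98} J.-P. Serre, \emph{Moursund lectures}, University of Oregon, 1998.

\bibitem[She25]{She25} M.~Sheng, \emph{Nonlinear Hodge correspondence in positive characteristic}, arXiv:2510.05578.

\bibitem[Sob15]{Sob15} P.~Sobaje, \emph{Exponentiation of commuting nilpotent varieties}, J. Pure Appl. Algebra \textbf{219} (2015), 2206--2217.

\bibitem[Sob18]{Sob18} P.~Sobaje, \emph{Unipotent elements and generalized exponential maps}, arXiv:1708.04153.

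\bibitem[SSW24]{SSW24} M.~Sheng, H.~Sun, and J.~Wang, \emph{A nonabelian Hodge correspondence for principal bundles in positive characteristic}, arXiv:2405.09947.

\bibitem[Tsu08]{Tsu08} T.~Tsujii, \emph{A simple proof of Pommerening--Premet theorem}, J. Algebra \textbf{320} (2008), 2196--2208.

\bibitem[UGA05]{UGA05} University of Georgia VIGRE Algebra Group, \emph{Varieties of nilpotent elements for simple Lie algebras II: Bad primes}, J. Algebra \textbf{292} (2005), 65--99.

\bibitem[Zha26]{Zha26} S.~Zhang, \emph{A note on Azumaya algebras and one-forms}, arXiv:2605.30279.

\end{thebibliography}

\end{document}
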